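\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\rL}{\mathord{\text{\rm L}}}
\newcommand{\rE}{\mathord{\text{\rm E}}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}

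\begin{document}

\title[Realization of refinement monoids by property (T) factors]{Tensor factors, equidecomposability and realization of refinement monoids by property (T) factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every countable conical refinement monoid with an order unit is the monoid of \emph{all} tensor factors of the tensor powers of a property (T) group factor, taken up to stable isomorphism. For instance, the diffuse tensor factors of a property (T) factor can form any prescribed countable abelian group. We deduce this from a rigidity theorem. Given an action of a countable group on a zero-dimensional space, we attach a Kazhdan group to each compact open set, in such a way that two of the group factors are stably isomorphic if and only if the two sets are equidecomposable.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

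Two factors $P$ and $Q$ are {\em stably isomorphic} if $P \ovt \mathbf B(\ell^2) \cong Q \ovt \mathbf B(\ell^2)$. Let $M$ be a type ${\rm II_1}$ factor with separable predual. We call {\em tensor monoid} of $M$ the set $\mathcal T(M)$ of stable isomorphism classes of finite factors $P$ such that $P \ovt Q \cong M^{\ovt n}$ for some factor $Q$ and some $n \geq 1$. It is a commutative monoid for the operation $[P] + [Q] = [P \ovt Q]$, and its zero is the class of the matrix algebras. To compute $\mathcal T(M)$, one has to find all tensor decompositions of the powers of $M$, and then to decide which of the resulting factors are stably isomorphic.

This paper deals with the {\em realization problem}: which monoids are of the form $\mathcal T(M)$? The unique prime factorization theorem of Ozawa--Popa \cite{OP03} and its successors (see e.g.\ \cite{DHI16, IM19}) produce finitely generated free monoids. For results of this kind under property (T), and their relation to Popa's conjecture on prime decompositions, see \cite{Da20}. Isono--Marrakchi proved that a full factor with separable predual has countably many tensor decompositions up to stable unitary conjugacy \cite[Theorem A]{IM19}, so that $\mathcal T(M)$ is countable when $M$ is full. They also constructed full factors with no prime factorization, and described all tensor factors for some of them \cite[Section 9]{IM19}. Recently, icc Kazhdan groups isomorphic to their own square were constructed in \cite{X26}. Thus $\mathcal T(M)$ need not be free even when $M$ has property (T).

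\subsection*{Realization of refinement monoids}

All monoids below are commutative. A monoid $S$ is {\em conical} if $a + b = 0$ forces $a = b = 0$. An element $u \in S$ is an {\em order unit} if every element of $S$ is a summand of a multiple of $u$. The monoid $\mathcal T(M)$ is always conical, with order unit $[M]$. One says that $S$ has {\em refinement} if whenever $a_1 + a_2 = b_1 + b_2$, there are $c_{ij} \in S$ with $a_i = c_{i1} + c_{i2}$ and $b_j = c_{1j} + c_{2j}$. This is the form that unique factorization takes when there need not be any primes.

Our main result solves the realization problem for all countable monoids with refinement.

\begin{letterthm}\label{thmA}
Let $S$ be any countable conical refinement monoid. There are countable groups $(G_s)_{s \in S}$, with $G_0$ trivial and $G_s$ an infinite icc Kazhdan group for $s \neq 0$, such that the following assertions hold:
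\begin{itemize}
\item [$(\rm i)$] $G_{a + b} \cong G_a \times G_b$ for all $a, b \in S$.
\item [$(\rm ii)$] If $\rL(G_a)$ and $\rL(G_b)$ are stably isomorphic, then $a = b$.
\item [$(\rm iii)$] If an amplification of $\rL(G_s)$ equals $P \ovt Q$, then $s = a + b$ for some $a, b \in S$ such that $P$ is stably isomorphic to $\rL(G_a)$ and $Q$ is stably isomorphic to $\rL(G_b)$.
\end{itemize}
In particular, if $u \neq 0$ is an order unit of $S$, then $M = \rL(G_u)$ is a type ${\rm II_1}$ factor with property {\rm (T)} and $(\mathcal T(M), [M]) \cong (S, u)$.
\end{letterthm}

Direct products have long been known to satisfy unexpected relations. Tyrer Jones \cite{TJ74} found a finitely generated group isomorphic to its cube but not to its square, and Ketonen \cite{Ke78} embedded every countable commutative semigroup into the semigroup of countable Boolean algebras. An embedding theorem says nothing about the other direct factors of the objects it produces. The point of Theorem \ref{thmA} is that $(\rm ii)$ and $(\rm iii)$ hold together: there are no further isomorphisms and no further tensor factors. Here are two consequences that need both.

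\begin{lettercor}\label{corB}
The following assertions hold:
\begin{itemize}
\item [$(\rm i)$] For every countable abelian group $A$, there is a property {\rm (T)} factor whose type ${\rm II_1}$ tensor factors, up to stable isomorphism, form a group isomorphic to $A$ under tensor product.
\item [$(\rm ii)$] For every countable subgroup $D \subset \R$ containing $1$, there is a property {\rm (T)} factor $M$ with $(\mathcal T(M), [M]) \cong (D \cap [0, +\infty), 1)$. For $D = \Q$, the factor $M$ has no prime tensor factor, and it has exactly one $n$-th tensor root up to stable isomorphism for every $n \geq 1$.
\end{itemize}
\end{lettercor}

We do not decide whether the tensor monoid of every full type ${\rm II_1}$ factor has refinement. If it does, Theorem \ref{thmA} lists all tensor monoids of such factors.

\subsection*{Equidecomposability and rigidity}

By a {\em Boolean space}, we mean a second countable, locally compact, totally disconnected Hausdorff space. Let a countable group $\Sigma$ act on a Boolean space $X$ by homeomorphisms. Compact open sets $U, V \subset X$ are {\em equidecomposable} if there are a finite clopen partition $U = \bigsqcup_i U_i$ and elements $\sigma_i \in \Sigma$ such that $V = \bigsqcup_i \sigma_i U_i$. By work of Dobbertin \cite{Do83} (see also \cite{We17}), every countable conical refinement monoid is a monoid of equidecomposability classes. Theorem \ref{thmA} therefore reduces to the next statement.

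\begin{letterthm}\label{thmC}
Let $\Sigma \curvearrowright X$ be any action of a countable group on a Boolean space. One can attach an infinite icc Kazhdan group $G(U)$ to each nonempty compact open set $U \subset X$ so that the following assertions hold:
\begin{itemize}
\item [$(\rm i)$] $G(U \sqcup V) \cong G(U) \times G(V)$.
\item [$(\rm ii)$] The sets $U$ and $V$ are equidecomposable if and only if $G(U) \cong G(V)$, if and only if $\rL(G(U))$ and $\rL(G(V))$ are stably isomorphic.
\item [$(\rm iii)$] If $\rL(G(U))^t = P \ovt Q$ with $P$ and $Q$ of type ${\rm II_1}$, there is a clopen partition $U = U_1 \sqcup U_2$ such that $P$ and $Q$ are stably isomorphic to $\rL(G(U_1))$ and $\rL(G(U_2))$.
\end{itemize}
\end{letterthm}

The tensor factors of $\rL(G(U))$ form the Boolean algebra of clopen subsets of $U$. This is of no help for $(\rm ii)$ when all the sets $U$ are Cantor sets, as happens for the monoids $A \sqcup \{0\}$ and $\Q \cap [0, +\infty)$ of Corollary \ref{corB}. We therefore build into the factor a second, larger Boolean algebra. It is made of commuting regular subfactors that need not be tensor factors, and we show that every stable isomorphism preserves it.

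Put $\Lambda = \F_2$ and $\Omega = \{0, 1\}^\Lambda$, with the shift action $(\lambda x)(\mu) = x(\lambda^{-1}\mu)$. The {\em fibers} of a closed set $Z \subset \Omega^2$ are those of the first coordinate map $Z \to \Omega$. A subset of $Z$ is {\em saturated} if it is a union of fibers.

\begin{letterthm}\label{thmD}
One can attach an infinite icc Kazhdan group $G_Z$ to each nonempty closed set $Z \subset \Omega^2$ so that the following assertions hold:
\begin{itemize}
\item [$(\rm i)$] $G_{\lambda Z} \cong G_Z$ for every $\lambda \in \Lambda$, and $G_Z = G_U \times G_{Z \setminus U}$ for every saturated clopen set $\emptyset \neq U \subsetneq Z$.
\item [$(\rm ii)$] If $\rL(G_Z)^t = P \ovt Q$ with $P$ and $Q$ of type ${\rm II_1}$, there is a saturated clopen set $U \subset Z$ such that $P$ and $Q$ are stably unitarily conjugate to $\rL(G_U)$ and $\rL(G_{Z \setminus U})$.
\item [$(\rm iii)$] If $\rL(G_Z)$ and $\rL(G_{Z'})$ are stably isomorphic, there is a homeomorphism $Z \to Z'$ that maps fibers onto fibers.
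\end{itemize}
\end{letterthm}

The group $G_Z$ is the image of one Kazhdan group in a product of quotients $G_z$, $z \in Z$. These quotients are obtained from the kernel of an iterated Rips construction \cite{OW04} by killing large powers, where the exponent used over $\lambda \in \Lambda$ depends on the coordinates of $z$ near $\lambda$. For related constructions of groups acting properly on hyperbolic graphs, see \cite{CO18, KV20}; in the latter paper, the relations also vary along an infinite covering. At each point $z$, we apply the dichotomy of Popa--Vaes \cite{PV12} to the coaction of $G_z$, as is done for a single quotient in \cite{CIK13}. Property (T) spreads the conclusion to a neighborhood of $z$, and compactness makes it global. Finally, to pass from Theorem \ref{thmD} to Theorem \ref{thmC}, we record the orbit of each point of $X$ in the topology of the fiber above it.

\tableofcontents

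\section{Preliminaries}

\subsection*{Intertwining and amplifications}

Let $\cN$ be a type ${\rm II_1}$ factor and let $B \subset 1_B \cN 1_B$ and $A \subset 1_A \cN 1_A$ be von Neumann subalgebras. Let $\mathcal G \subset \mathcal U(B)$ be a group that generates $B$. By \cite[Section 2]{Po03} (see also \cite[Appendix F]{BO08}), the following conditions are equivalent, and we then write $B \preceq A$:
\begin{itemize}
\item There are projections $e \in B$ and $f \in A$, a unital normal $\ast$-homomorphism $\psi : eBe \to fAf$ and a nonzero partial isometry $v \in e \cN f$ with $bv = v\psi(b)$ for all $b \in eBe$.
\item No net $(w_i)_i$ in $\mathcal G$ satisfies $\|\rE_A(x^* w_i y)\|_2 \to 0$ for all $x, y \in 1_B \cN 1_A$.
\item The bimodule $1_B \rL^2(\cN) \otimes_A \rL^2(\cN) 1_B$ has a nonzero $B$-central vector.
\end{itemize}
The relation is unchanged if $\cN$ or $A$ is amplified. We may thus use it for subalgebras of finite corners of a type ${\rm II_\infty}$ factor. It persists if $B$ is replaced by a unital subalgebra, or $A$ by a larger algebra.

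Put $B^c = B' \cap 1_B \cN 1_B$. We say that $B$ is {\em regular} if its normalizer in $1_B \cN 1_B$ generates $1_B \cN 1_B$. We need three standard facts.
\begin{itemize}
\item [(I1)] If $B \preceq A$, then $A^c \preceq B^c$ \cite[Lemma 3.5]{Va07}.
\item [(I2)] If $\cN$ has separable predual and $B \npreceq A$, then $B_0 \npreceq A$ for some abelian von Neumann subalgebra $B_0 \subset B$ \cite[Corollary F.14]{BO08}.
\item [(I3)] Let $P \ovt Q = (M_1 \ovt M_2)^t$, where all four factors are of type ${\rm II_1}$. If $P \preceq M_1$ and $Q \preceq M_2$, then $P$ is stably unitarily conjugate to $M_1$ and $Q$ to $M_2$. In particular, they are stably isomorphic. This follows from (I1) and \cite[Proposition 12]{OP03}; see \cite[Proposition 3.5]{IM19}.
\end{itemize}

\subsection*{Property (T)}

We refer to \cite{CJ83, Po86, Po01} for the following facts. The factor of an infinite icc Kazhdan group has property (T). This property passes to amplifications and to tensor factors. Let $B$ be a type ${\rm II_1}$ factor with property (T) contained in a corner of a tracial von Neumann algebra $\cN$.
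\begin{itemize}
\item [(T1)] If $(\cN_i)_i$ is an increasing net of von Neumann subalgebras that generates $\cN$, then $\|b - \rE_{\cN_i}(b)\|_2 \to 0$ uniformly for $b$ in the unit ball $\Ball(B)$.
\item [(T2)] If $B$ is amenable relative to $A \subset \cN$ in the sense of \cite{OP07}, then $B \preceq A$. Indeed, the bimodule above has almost central unit vectors, hence a nonzero central vector.
\end{itemize}

\subsection*{Groups acting on hyperbolic graphs}

Let $\overline G$ be a countable group that acts properly on a connected hyperbolic graph of bounded degree. Then $\overline G$ is weakly amenable \cite{Oz07}. It also has property (S): there is a map $\eta : \overline G \to \operatorname{Prob}(\overline G)$ with $\lim_{k \to \infty} \|\eta(gkh) - g \cdot \eta(k)\|_1 = 0$ for all $g, h \in \overline G$ (see \cite{BDV17} and \cite[Sections 5.3 and 15.2]{BO08}). Taking $h = g^{-1}$, we see that {\em the centralizer of an infinite subgroup of $\overline G$ is amenable}.

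We use the dichotomy of Popa--Vaes in the following form.

\begin{thm}[{\cite{PV12}, \cite[Theorem F]{BDV17}}]\label{thm-PV}
Let $R$ be a normal subgroup of a countable icc group $G$, and assume that $G/R$ is weakly amenable and has property {\rm (S)}. Put $\cN = \mathbf M_n(\C) \otimes \rL(G)$ and define the coaction
$$\Phi : \cN \to \cN \ovt \rL(G/R), \qquad \Phi(a \otimes u_g) = (a \otimes u_g) \otimes u_{gR}.$$
If $B_0 \subset p \cN p$ is abelian and $B_0 \npreceq \rL(R)$, then $\Phi(B_0^c)$ is amenable relative to $\cN \otimes 1$.
\end{thm}

\subsection*{Refinement monoids and measures}

The next statement is due to Dobbertin and Vaught (see \cite{Do83, We17}). We include its short proof.

\begin{prop}\label{prop-measure}
Let $S \neq \{0\}$ be a countable conical refinement monoid. There are an action $\Sigma \curvearrowright X$ of a countable group on a Boolean space and a finitely additive $S$-valued function $\mu$ on the compact open subsets of $X$ with the following properties:
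\begin{itemize}
\item [$(\rm i)$] For all $a, b \in S$, there are disjoint sets $U, V$ with $\mu(U) = a$ and $\mu(V) = b$.
\item [$(\rm ii)$] $\mu(U) = \mu(V)$ if and only if $U$ and $V$ are equidecomposable.
\end{itemize}
\end{prop}

\begin{proof}
Let $X_0$ be a countable set whose points are labelled by the nonzero elements of $S$, each label being used infinitely often. We obtain $X_{k+1}$ from $X_k$ by splitting finitely many points in two, where the two new labels are nonzero and add up to the old one.

Suppose that the labels $c_i$ of a finite subset of $X_k$ add up to $a + b$. By refinement, $c_i = a_i + b_i$ with $\sum_i a_i = a$ and $\sum_i b_i = b$. Split the points for which $a_i$ and $b_i$ are both nonzero. The subset then becomes a disjoint union of two sets with total labels $a$ and $b$. There are countably many tasks of this kind, so we can arrange that each is performed at some stage. Let $X$ be the inverse limit of the $X_k$, and let $\mu$ be the total label. Then $(\rm i)$ holds, and every equality $\mu(U) = a + b$ comes from a clopen partition of $U$. Since $S$ is conical, $\mu(U) = 0$ only if $U = \emptyset$.

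Assume that $\mu(U) = \mu(V)$. If two finite clopen partitions of $U$ and $V$ are matched by a $\mu$-preserving bijection, then every refinement of one is matched by a refinement of the other. Going back and forth, we obtain a $\mu$-preserving homeomorphism $U \to V$. For every disjoint such pair, extend this map to an involution of $X$ supported on $U \cup V$. Let $\Sigma$ be the countable group generated by these involutions. It preserves $\mu$. Any two sets of equal measure are disjoint from a third set of that measure, so they lie in one $\Sigma$-orbit.
\end{proof}

\section{A continuous family of Kazhdan groups}\label{section:groups}

\subsection*{Open families of normal subgroups}

Let $E$ be a finitely generated group and $T$ a compact Hausdorff space. A family $(K_z)_{z \in T}$ of normal subgroups of $E$ is {\em open} if $\{z \mid g \in K_z\}$ is open for every $g \in E$. For $A \subset T$, put $K_A = \bigcap_{z \in A} K_z$, with $K_\emptyset = E$.

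\begin{lem}\label{lem-open}
Let $(K_z)_{z \in T}$ be an open family.
\begin{itemize}
\item [$(\rm i)$] Assume that $E/K_T$ is perfect. If $A, B \subset T$ are closed and $K_a K_b = E$ for all $a \in A$ and $b \in B$, then $K_A K_B = E$.
\item [$(\rm ii)$] Assume that $T$ has no isolated point, that $K_z \neq E$ for all $z$, and that $K_z K_{z'} = E$ for all $z \neq z'$. Then every $K_z$ has infinite index.
\end{itemize}
\end{lem}

\begin{proof}
$(\rm i)$ Let $L, L_1, L_2$ be normal subgroups with $E/L$ perfect. Since $[L_1, L_2] \subset L_1 \cap L_2$, we have
\begin{equation}\label{eq:perfect}
L_1 L = L_2 L = E \quad \Longrightarrow \quad (L_1 \cap L_2) L = E.
\end{equation}
For $a \in A$ and $b \in B$, write each of finitely many generators of $E$ as an element of $K_a K_b$. By openness, there are neighborhoods $O \ni a$ and $O' \ni b$ with $K_O K_{O'} = E$. Fix $a$ and cover $B$ by finitely many sets $O'$. By \eqref{eq:perfect}, we get a neighborhood $O$ of $a$ with $K_O K_B = E$. Now cover $A$ by finitely many such sets and apply \eqref{eq:perfect} again.

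$(\rm ii)$ If $K_z$ has finite index, it is finitely generated. Then $K_z \subset K_{z'}$ for some $z' \neq z$, and $K_{z'} = K_z K_{z'} = E$. This is a contradiction.
\end{proof}

\subsection*{The groups $G_z$}

In a torsion-free hyperbolic group, each nontrivial element lies in a unique maximal cyclic subgroup, and that subgroup is its own normalizer. The next result is a consequence of geometric small cancellation theory. It is proved in Appendix \ref{appendix}.

\begin{prop}\label{prop-filling}
Let $\Gamma$ be a torsion-free hyperbolic group and $\cC$ a finite union of conjugacy classes of maximal cyclic subgroups. There is $p_0$ with the following property. Let $H < \Gamma$ be a subgroup containing all members of $\cC$. Let $C \mapsto p(C)$ be a bounded function from $\cC$ to the primes larger than $p_0$ that is invariant under conjugation by $H$. Put $K = \langle C^{p(C)} \mid C \in \cC \rangle$, where $C^p$ is the subgroup of index $p$ in $C$. Then:
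\begin{itemize}
\item [$(\rm i)$] The image of each $C \in \cC$ in $H/K$ has order $p(C)$.
\item [$(\rm ii)$] $H/K$ acts properly on a connected hyperbolic graph of bounded degree.
\item [$(\rm iii)$] Every nontrivial finite subgroup of $H/K$ has prime order.
\end{itemize}
\end{prop}

By \cite[Theorem 1.1]{OW04}, every finitely presented group is the quotient of a torsion-free hyperbolic group by a nontrivial normal Kazhdan subgroup. Applying this twice, we obtain surjections
$$\Gamma \longrightarrow \Gamma_0 \longrightarrow \Lambda = \F_2,$$
where $\Gamma$ and $\Gamma_0$ are torsion-free hyperbolic and the two kernels $N \lhd \Gamma$ and $H_0 \lhd \Gamma_0$ are nontrivial Kazhdan groups. Let $q : \Gamma \to \Lambda$ be the composition and put $H = \ker q$. Since $H/N = H_0$, the group $H$ is Kazhdan. In particular, $N$, $H_0$ and $H$ are finitely generated and have finite abelianizations.

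Since $\Lambda$ is torsion-free, $H_0$ is closed under taking roots in $\Gamma_0$. So $H_0$ is generated by finitely many maximal cyclic subgroups of $\Gamma_0$. Choose one subgroup in each of their $\Gamma_0$-conjugacy classes, and lift generators of the chosen subgroups to $g_1, \dots, g_m \in H$. Likewise, $N$ is generated by finitely many maximal cyclic subgroups of $\Gamma$. Let $\langle g_{m+1}\rangle, \dots, \langle g_n \rangle$ represent their distinct $\Gamma$-conjugacy classes. The groups $\langle g_1 \rangle, \dots, \langle g_n\rangle$ are then maximal cyclic in $\Gamma$ and pairwise nonconjugate.

Let $\cC_0$ (resp.\ $\cC_1$) be the set of all $\Gamma$-conjugates of the $\langle g_i \rangle$ with $i \leq m$ (resp.\ $i > m$), and put $\cC = \cC_0 \sqcup \cC_1$. The formula
$$\ell(\gamma \langle g_i \rangle \gamma^{-1}) = q(\gamma)$$
defines a map $\ell : \cC \to \Lambda$, because $\langle g_i\rangle$ is its own normalizer and lies in $H$. For the same reason applied in $\Gamma_0$, the value $\ell(C)$ for $C \in \cC_0$ only depends on the image of $C$ in $\Gamma_0$. Fix a finite set $\cS \subset \cC$ such that $\cS$ generates $H$ and $\cS \cap \cC_1$ generates $N$. Put $W = \{\ell(C)^{-1} \mid C \in \cS\} \subset \Lambda$.

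Choose pairwise distinct primes $p[\alpha, \beta]$, for $\alpha, \beta \in \{0, 1\}^W$. We take them larger than the orders of the abelianizations of $N$ and $H$, and larger than the constants $p_0$ of Proposition \ref{prop-filling} for $(\Gamma, \cC)$ and for $\Gamma_0$ with the image of $\cC_0$. For $z = (x, y) \in \Omega^2$ and $C \in \cC$ with $\ell(C) = \lambda$, put
$$p(z, C) = \begin{cases} p[(\lambda^{-1}x)|_W, \, 0] & \text{if } C \in \cC_0, \\ p[(\lambda^{-1}x)|_W, \, (\lambda^{-1}y)|_W] & \text{if } C \in \cC_1. \end{cases}$$
Define
$$K_z = \langle C^{p(z, C)} \mid C \in \cC \rangle \quad \text{and} \quad G_z = H/K_z.$$
We have $p(q(\gamma) z, \gamma C \gamma^{-1}) = p(z, C)$, and therefore
\begin{equation}\label{eq:equivariance}
\gamma K_z \gamma^{-1} = K_{q(\gamma) z} \quad \text{for all } \gamma \in \Gamma.
\end{equation}
In particular, $K_z$ is normal in $H$ and Proposition \ref{prop-filling} applies to $G_z$. Each function $z \mapsto p(z, C)$ is locally constant, so the family $(K_z)_{z \in \Omega^2}$ is open.

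\begin{lem}\label{lem-independence}
Let $A, B \subset \Omega^2$ be disjoint closed sets. Then $(N \cap K_A)(N \cap K_B) = N$. If the first coordinate projections of $A$ and $B$ are disjoint, then $K_A K_B = H$.
\end{lem}

\begin{proof}
Let $z = (x, y)$ and $z' = (x', y')$ differ at the coordinate $\lambda \in \Lambda$. Choose $\gamma \in \Gamma$ with $q(\gamma) = \lambda$. For $C \in \cS$, the subgroup $D = \gamma C \gamma^{-1}$ satisfies $\lambda = \ell(D)\ell(C)^{-1} \in \ell(D) W$. Hence the primes $p(z, D)$ and $p(z', D)$ are distinct if $C \in \cC_1$. They are also distinct if $C \in \cC_0$ and $x(\lambda) \neq x'(\lambda)$. When they are distinct, $D = D^{p(z, D)} D^{p(z', D)}$. Since $N$ and $H$ are normal in $\Gamma$, the conjugates by $\gamma$ of $\cS \cap \cC_1$ and of $\cS$ still generate $N$ and $H$. This proves the lemma when $A$ and $B$ are points.

Let $r$ be the product of all the chosen primes. Then $C^r \subset K_{\Omega^2}$ for every $C \in \cC$. So the abelianizations of $H/K_{\Omega^2}$ and $N/(N \cap K_{\Omega^2})$ have exponent dividing $r$, while their orders are prime to $r$. Both groups are thus perfect, and Lemma \ref{lem-open} $(\rm i)$ concludes the proof.
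\end{proof}

\begin{lem}\label{lem-stalk}
Let $z = (x, y) \in \Omega^2$ and let $N_z$ be the image of $N$ in $G_z$.
\begin{itemize}
\item [$(\rm i)$] The subgroup $N K_z$ only depends on $x$ and has infinite index in $H$.
\item [$(\rm ii)$] The group $N_z$ is infinite, and every nontrivial element of $G_z$ has infinitely many conjugates under $N_z$.
\end{itemize}
\end{lem}

\begin{proof}
$(\rm i)$ The image $K^0_x$ of $K_z$ in $H_0$ is generated by the images of the groups $C^{p(z, C)}$ with $C \in \cC_0$. So it only depends on $x$, and $(K_x^0)_{x \in \Omega}$ is an open family. We have $K_x^0 \neq H_0$ by Proposition \ref{prop-filling} $(\rm i)$ applied in $\Gamma_0$. We have $K_x^0 K_{x'}^0 = H_0$ for $x \neq x'$ by Lemma \ref{lem-independence}. Now apply Lemma \ref{lem-open} $(\rm ii)$.

$(\rm ii)$ The same reasoning applied to the family $(N \cap K_z)_z$ shows that $N_z$ is infinite. Being Kazhdan, it is nonamenable. Let $V \lhd G_z$ be the group of elements with finitely many $N_z$-conjugates. A finitely generated subgroup of $V$ is centralized by a finite index subgroup of $N_z$. By Proposition \ref{prop-filling} $(\rm ii)$ and property (S), it must be finite. So $V$ is locally finite, and Proposition \ref{prop-filling} $(\rm iii)$ shows that $V$ is trivial or of prime order.

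Assume that $V$ has prime order. If $\overline C$ is the image of some $C \in \cC$, then $V \overline C$ is a finite group, so it has prime order and $\overline C \subset V$. As $\cC$ generates $H$, we get $G_z = V$. This is impossible since $G_z$ is infinite.
\end{proof}

\subsection*{The groups $G_Z$}

For a nonempty closed set $Z \subset \Omega^2$, define the Kazhdan group
$$G_Z = H/K_Z.$$
For $z \in Z$ and for a clopen subset $U \subset Z$, we use the following normal subgroups of $G_Z$:
$$R_z = K_z/K_Z, \qquad R_U = K_U/K_Z, \qquad D_U = (N \cap K_{Z \setminus U}) K_Z/K_Z.$$
Thus $G_Z/R_z = G_z$, $R_Z = \{1\}$ and $D_U \subset R_{Z \setminus U}$. The normal subgroups $R_U$ and $R_{Z \setminus U}$ intersect trivially, so they commute. By openness, $R_z$ is the directed union of the groups $R_U$ as $U$ runs over the clopen neighborhoods of $z$.

\begin{prop}\label{prop-sections}
The group $G_Z$ is infinite and icc. For every nonempty clopen set $U \subset Z$, the following assertions hold:
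\begin{itemize}
\item [$(\rm i)$] If $U$ is saturated, then $G_Z = R_{Z \setminus U} \times R_U$ and $R_{Z \setminus U} \cong G_U$.
\item [$(\rm ii)$] If $U$ is not saturated, then $R_U R_{Z \setminus U}$ has infinite index in $G_Z$.
\item [$(\rm iii)$] $\rL(D_U) \subset \rL(G_Z)$ is a regular type ${\rm II_1}$ subfactor with property {\rm (T)}, and $\rL(D_U)^c = \rL(R_U)$.
\end{itemize}
\end{prop}

\begin{proof}
A nontrivial element of $G_Z$ has a nontrivial image in some $G_z$. So $G_Z$ is infinite and icc by Lemma \ref{lem-stalk} $(\rm ii)$. Item $(\rm i)$ follows from Lemma \ref{lem-independence}.

$(\rm ii)$ Take $z \in U$ and $z' \in Z \setminus U$ in the same fiber. Then $K_U K_{Z \setminus U} \subset K_z K_{z'} \subset N K_z$, which has infinite index by Lemma \ref{lem-stalk} $(\rm i)$.

$(\rm iii)$ By Lemma \ref{lem-independence}, the image of $N$ in $G_Z$ is $D_U \times D_{Z \setminus U}$. So $D_U$ is a quotient of $N$ and is Kazhdan. For $z \in U$, we have $D_{Z \setminus U} \subset R_z$, so that $D_U$ maps onto $N_z$. By Lemma \ref{lem-stalk} $(\rm ii)$, the group $D_U$ is infinite and every $g \in G_Z \setminus R_U$ has infinitely many $D_U$-conjugates. Since $R_U$ commutes with $D_U$, this gives $\rL(D_U)^c = \rL(R_U)$. Since $D_U \cap R_U = \{1\}$, it also shows that $D_U$ is icc. Regularity holds because $D_U$ is normal.
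\end{proof}

\section{Supports of regular subfactors}\label{section:supports}

Fix a nonempty closed set $Z \subset \Omega^2$. Put $G = G_Z$, $M = \rL(G)$ and $\cM = \mathbf B(\ell^2) \ovt M$, and regard $M$ as a corner of $\cM$. We study subalgebras of finite corners $p \cM p$. After a unitary conjugation, we may always assume that $p$ lies in $\cN = \mathbf M_n(\C) \otimes M$ for some $n$.

\subsection*{Intertwining into normal subgroups}

Let $R \lhd G$ be a normal subgroup and put $\cN_R = \mathbf M_n(\C) \otimes \rL(R)$. For a finite set $F \subset G/R$, let $P_F$ be the orthogonal projection of $\rL^2(\cN)$ onto the closed span of the elements $a \otimes u_g$ with $gR \in F$. Since $R$ is normal, the intertwining criterion takes the following form. If a group $\mathcal G \subset \mathcal U(B)$ generates $B \subset p\cN p$, then $B \npreceq \rL(R)$ if and only if there is a net $(w_i)_i$ in $\mathcal G$ such that
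\begin{equation}\label{eq:criterion}
\|P_F(w_i)\|_2 \to 0 \quad \text{for every finite set } F \subset G/R.
\end{equation}
The coaction $\Phi$ of Theorem \ref{thm-PV} satisfies $\Phi(w) = \sum_{h \in G/R} P_{\{h\}}(w) \otimes u_h$. So the same condition also characterizes $\Phi(B) \npreceq \cN \otimes 1$, and we obtain
\begin{equation}\label{eq:coaction}
B \preceq \rL(R) \quad \Longleftrightarrow \quad \Phi(B) \preceq \cN \otimes 1.
\end{equation}

Call a set $\mathcal X \subset \rL^2(\cN)$ {\em $R$-tight} if for every $\varepsilon > 0$, there is a finite set $F \subset G/R$ with $\|\xi - P_F(\xi)\|_2 \leq \varepsilon$ for all $\xi \in \mathcal X$. The next lemma belongs to the circle of ideas of \cite[Section 2]{Va10} and \cite[Section 2]{DHI16}.

\begin{lem}\label{lem-tight}
Let $B \subset p \cN p$ be a regular subfactor.
\begin{itemize}
\item [$(\rm i)$] $B \preceq \rL(R)$ if and only if $\Ball(B)$ is $R$-tight.
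\item [$(\rm ii)$] If $R_1, R_2 \lhd G$, $B \preceq \rL(R_1)$ and $B \preceq \rL(R_2)$, then $B \preceq \rL(R_1 \cap R_2)$.
\item [$(\rm iii)$] If $p \cN p = P \ovt Q$, $P \preceq \rL(R)$ and $Q \preceq \rL(R)$, then $G/R$ is finite.
\end{itemize}
\end{lem}

\begin{proof}
$(\rm i)$ Tightness rules out \eqref{eq:criterion}. Conversely, assume that $B \preceq \cN_R$. Let $\mathcal E$ be the set of vectors $\xi \in p\rL^2(\cN)$ for which $\Ball(B)\xi$ is $R$-tight. It is a closed subspace. It is invariant under right multiplication by the elements $a \otimes u_g$, hence by $\cN$. So $\mathcal E = r \rL^2(\cN)$ for a projection $r \leq p$ in $\cN$.

Let $u \in \mathcal U(p\cN p)$ normalize $B$ and let $\xi \in \mathcal E$. For $u_0 \in \Ball(\cN)$ with finite Fourier support, $\xi_0 \in \cN$ and $b \in \Ball(B)$, we have
$$\|(u - u_0) b \xi\|_2 \leq \|u - u_0\|_2 \, \|\xi_0\|_\infty + 2 \|\xi - \xi_0\|_2.$$
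The right hand side can be made arbitrarily small, and $u_0 \Ball(B) \xi$ is $R$-tight. So $\Ball(B) u \xi = u \Ball(B) \xi$ is $R$-tight, that is, $u \xi \in \mathcal E$. Hence $r$ commutes with the normalizer of $B$, and $r \in \{0, p\}$ by regularity.

Take $e, f, \psi, v$ witnessing $B \preceq \cN_R$. Since $B$ is a finite factor, there are partial isometries $w_1, \dots, w_k \in B$ with $\sum_j w_j w_j^* = p$ and $w_j^* w_j \leq e$. For $b \in \Ball(B)$, we have $bv = \sum_j w_j v \, \psi(w_j^* b e)$. As each $P_F$ is right $\cN_R$-modular, we get $v \in \mathcal E$. Thus $r = p$, and $p \in \mathcal E$ as required.

$(\rm ii)$ If $F_1 \subset G/R_1$ and $F_2 \subset G/R_2$ are finite, then $P_{F_1} P_{F_2} = P_F$ for a finite set $F \subset G/(R_1 \cap R_2)$. Now use $(\rm i)$.

$(\rm iii)$ The subfactors $P$ and $Q$ are regular, so their unit balls are $R$-tight. Let $u \in \mathcal U(P)$ and $w \in \mathcal U(Q)$. Since $\|P_F(u)\|_\infty \leq |F|$, we have
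$$\|uw - P_F(u) P_{F'}(w)\|_2 \leq \|u - P_F(u)\|_2 + |F| \, \|w - P_{F'}(w)\|_2,$$
and $P_F(u)P_{F'}(w)$ lies in the range of $P_{FF'}$. Choosing first $F$ and then $F'$, we see that the group of all products $uw$ is $R$-tight. This group generates $p\cN p$. Hence $p \cN p \preceq \rL(R)$, and so $\cN \preceq \rL(R)$. By $(\rm i)$, the set $\{1 \otimes u_g \mid g \in G\}$ is $R$-tight, which means that $G/R$ is finite.
\end{proof}

\subsection*{Supports}

\begin{df}
The {\em support} of a von Neumann subalgebra $B$ of a finite corner of $\cM$ is the set
$$\supp_Z(B) = \{z \in Z \mid B \npreceq \rL(R_z)\}.$$
We call $B$ {\em admissible} if it is a regular type ${\rm II_1}$ subfactor with property (T).
\end{df}

If $B_0 \subset B$ is a unital inclusion, then $\supp_Z(B_0) \subset \supp_Z(B)$.

\begin{prop}\label{prop-support}
Let $B, B_1, B_2 \subset p \cM p$ be admissible subfactors with unit $p$.
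\begin{itemize}
\item [$(\rm i)$] For every clopen set $U \subset Z$, we have $U \cap \supp_Z(B) = \emptyset$ if and only if $B \preceq \rL(R_U)$.
\item [$(\rm ii)$] The set $\supp_Z(B)$ is closed and nonempty.
\item [$(\rm iii)$] If $B_1$ and $B_2$ commute, then $\supp_Z(B_1) \cap \supp_Z(B_2) = \emptyset$.
\end{itemize}
\end{prop}

\begin{proof}
We first claim that every $z \notin \supp_Z(B)$ has a clopen neighborhood $U$ such that $B \preceq \rL(R_U)$. Write $\rE_z$ and $\rE_U$ for the trace preserving conditional expectations onto $\cN_{R_z}$ and $\cN_{R_U}$. Take $e, f, \psi, v$ witnessing $B \preceq \cN_{R_z}$, and put $a = \rE_z(v^*v) \neq 0$. For $U \ni z$ and $w \in \mathcal U(eBe)$, we have
$$\rE_U(v^* w v) = \rE_U(a \psi(w)) \quad \text{and} \quad \|a \psi(w)\|_2 = \|a\|_2.$$
The distance from $a\psi(w)$ to $\rL^2(\cN_{R_U})$ is at most
$$\|a \psi(w) - \rE_U(a) \rE_U(\psi(w))\|_2 \leq \|a - \rE_U(a)\|_2 + \|\psi(w) - \rE_U(\psi(w))\|_2.$$
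As $U$ decreases to $z$, the algebras $\cN_{R_U}$ increase and generate $\cN_{R_z}$. The factor $\psi(eBe)$ has property (T). By (T1), the right hand side tends to $0$ uniformly in $w$. So for some $U \ni z$, we have $\|\rE_U(v^* w v)\|_2 \geq \|a\|_2/2$ for all $w \in \mathcal U(eBe)$. Hence $eBe \preceq \rL(R_U)$, and the claim follows.

$(\rm i)$ If $B \preceq \rL(R_U)$, then $B \preceq \rL(R_z)$ for all $z \in U$, because $R_U \subset R_z$. Conversely, assume that $U$ misses $\supp_Z(B)$. By the claim and compactness, $U$ is covered by clopen sets $U_1, \dots, U_k$ with $B \preceq \rL(R_{U_j})$. We have $\bigcap_j R_{U_j} \subset R_U$, so Lemma \ref{lem-tight} $(\rm ii)$ gives $B \preceq \rL(R_U)$.

$(\rm ii)$ The support is closed by the claim. If it were empty, $(\rm i)$ would give $B \preceq \rL(R_Z) = \C 1$, whereas $B$ is diffuse.

$(\rm iii)$ Let $z \in \supp_Z(B_1)$. By (I2), there is an abelian subalgebra $B_0 \subset B_1$ with $B_0 \npreceq \rL(R_z)$. By Proposition \ref{prop-filling} $(\rm ii)$, Theorem \ref{thm-PV} applies to $G/R_z = G_z$. Since $B_2 \subset B_0^c$, the algebra $\Phi(B_2)$ is amenable relative to $\cN \otimes 1$. By (T2) and \eqref{eq:coaction}, we get $B_2 \preceq \rL(R_z)$.
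\end{proof}

\section{Proofs of the main results}

\subsection*{Proof of Theorem \ref{thmD}}

We use the groups $G_Z$ of Section \ref{section:groups}.

\begin{proof}[Proof of Theorem \ref{thmD}]
$(\rm i)$ This follows from \eqref{eq:equivariance} and Proposition \ref{prop-sections} $(\rm i)$.

$(\rm ii)$ The subfactors $P$ and $Q$ are admissible and commute. By Proposition \ref{prop-support}, their supports are disjoint nonempty closed sets. Choose a clopen set $U \subset Z$ such that
\begin{equation}\label{eq:separation}
\supp_Z(P) \subset U \quad \text{and} \quad \supp_Z(Q) \subset Z \setminus U.
\end{equation}
By Proposition \ref{prop-support} $(\rm i)$, we have $P \preceq \rL(R_{Z \setminus U})$ and $Q \preceq \rL(R_U)$. By Lemma \ref{lem-tight} $(\rm iii)$, the group $R_U R_{Z \setminus U}$ has finite index. So $U$ is saturated and $G_Z = R_{Z \setminus U} \times R_U$, by Proposition \ref{prop-sections}. We conclude by (I3).

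$(\rm iii)$ Realize $M = \rL(G_Z)$ and $M' = \rL(G_{Z'})$ as finite corners of one type ${\rm II_\infty}$ factor $\cM$. Section \ref{section:supports} then applies both to $Z$ and to $Z'$. We mark the subgroups of $G_{Z'}$ with a prime. For clopen sets $U \subset Z$ and $V \subset Z'$, put
$$A_U = \rL(D_U) \subset M, \qquad B_V = \rL(D'_V) \subset M',$$
$$\theta(V) = \supp_Z(B_V) \subset Z, \qquad \theta'(U) = \supp_{Z'}(A_U) \subset Z'.$$
We have $\theta(\emptyset) = \emptyset$ and $\theta'(\emptyset) = \emptyset$. When $U$ and $V$ are nonempty, $A_U$ and $B_V$ are admissible, so $\theta(V)$ and $\theta'(U)$ are closed and nonempty. The key point is the symmetry
\begin{equation}\label{eq:symmetry}
U \cap \theta(V) = \emptyset \quad \Longleftrightarrow \quad \theta'(U) \cap V = \emptyset.
\end{equation}
To prove it, we may assume that $U$ and $V$ are nonempty. By Propositions \ref{prop-sections} $(\rm iii)$ and \ref{prop-support} $(\rm i)$, the left hand side means that $B_V \preceq A_U^c$, and the right hand side means that $A_U \preceq B_V^c$. If $B_V \preceq A_U^c$, then $(A_U^c)^c \preceq B_V^c$ by (I1), and so $A_U \preceq B_V^c$. The converse is symmetric.

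By \eqref{eq:symmetry}, a clopen set misses $\theta(V_1 \cup V_2)$ if and only if it misses both $\theta(V_1)$ and $\theta(V_2)$. These sets are closed, so $\theta(V_1 \cup V_2) = \theta(V_1) \cup \theta(V_2)$. By \eqref{eq:symmetry} again, no nonempty clopen set misses $\theta(Z')$, so $\theta(Z') = Z$. The factors $B_V$ and $B_{Z' \setminus V}$ commute, so $\theta(V)$ and $\theta(Z' \setminus V)$ are disjoint by Proposition \ref{prop-support} $(\rm iii)$. It follows that $\theta$ is a Boolean homomorphism into the clopen subsets of $Z$. The same argument applies to $\theta'$. Passing to complements in \eqref{eq:symmetry}, we obtain
$$U \subset \theta(V) \Leftrightarrow \theta'(U) \subset V \qquad \text{and} \qquad \theta(V) \subset U \Leftrightarrow V \subset \theta'(U).$$
Hence $\theta$ and $\theta'$ are inverse to each other. By Stone duality, they come from a homeomorphism $Z \to Z'$.

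Let $\emptyset \neq V \subsetneq Z'$ be a saturated clopen set. Then $M' = P \ovt Q$, where $P = \rL(R'_{Z' \setminus V})$ contains $B_V$ and $Q = \rL(R'_V)$ contains $B_{Z' \setminus V}$. The proof of $(\rm ii)$ gives a saturated clopen set $U \subset Z$ satisfying \eqref{eq:separation}. Then $\theta(V) \subset U$ and $\theta(Z' \setminus V) \subset Z \setminus U$, so $\theta(V) = U$ is saturated. Likewise, $\theta'$ preserves saturated sets. Two points lie in the same fiber exactly when no saturated clopen set separates them. So the homeomorphism maps fibers onto fibers.
\end{proof}

\subsection*{Proof of Theorem \ref{thmC}}

We first encode equidecomposability in the topology of a map. For $\pi : Y \to X$ and $U \subset X$, write $Y_U = \pi^{-1}(U)$ and $Y_x = \pi^{-1}(x)$.

\begin{lem}\label{lem-coding}
Let $\Sigma$ be a countably infinite group acting on a Boolean space $X$. There are a Boolean $\Sigma$-space $Y$ and a proper continuous equivariant surjection $\pi : Y \to X$ with the following property. If $U, V \subset X$ are compact open and some homeomorphism $Y_U \to Y_V$ maps fibers of $\pi$ onto fibers of $\pi$, then $U$ and $V$ are equidecomposable.
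\end{lem}

\begin{proof}
For $n \geq 1$, let $T_n$ be the compact space obtained from a Cantor set and the ordinal interval $[0, \omega^n]$ by identifying $\omega^n$ with a point $t_n$ of the Cantor set. Say that a point of a topological space has {\em type} $n$ if it has an open neighborhood that is homeomorphic, as a pointed space, to an open neighborhood of $t_n$ in $T_n$. The point $t_n$ is the only point of $T_n$ all of whose neighborhoods are uncountable and contain isolated points. So no other point of $T_n$ has a type. Moreover, in every neighborhood of $t_n$, the points that have a countable neighborhood realize exactly the Cantor--Bendixson ranks $0, \dots, n - 1$. So a point has at most one type.

Let $(O_n)_{n \geq 1}$ list the compact open subsets of $X$, each of them infinitely often. For $x \in X$, put $I(x) = \{n \mid x \in O_n\}$. This set is infinite, and $I(x) \triangle I(x')$ is infinite when $x \neq x'$. Let $T = \{\ast\} \cup \bigsqcup_n T_n$ and $\widehat T = \{\infty\} \cup (\Sigma \times T)$ be the one-point compactifications. Let $Y \subset X \times \widehat T$ consist of the points
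$$(x, \infty), \qquad (x, (\sigma, \ast)), \qquad (x, (\sigma, t)) \ \text{ with } t \in T_n \text{ and } n \in I(\sigma^{-1}x).$$
The complement of $Y$ is the union of the open sets $(X \setminus \sigma O_n) \times \{\sigma\} \times T_n$. So $Y$ is closed, and the first projection $\pi : Y \to X$ is proper and onto. The set $Y$ is invariant under the diagonal action of $\Sigma$, where $\Sigma$ acts on $\widehat T$ by left translation in the first variable.

Consider a fiber $Y_x$ as a topological space. The points $(\sigma, t_n)$ with $n \in I(\sigma^{-1}x)$ have type $n$. Their accumulation points are $\infty$ and the points $(\sigma, \ast)$. These accumulation points have no type, because a point with a type is isolated among such points. Among the accumulation points, the $(\sigma, \ast)$ are isolated and $\infty$ is not. Finally, the types that occur in a small enough neighborhood of $(\sigma, \ast)$ form a cofinite subset of $I(\sigma^{-1}x)$. Therefore, any homeomorphism $Y_x \to Y_{x'}$ sends $(1, \ast)$ to a point $(\sigma, \ast)$ with $\sigma^{-1}x' = x$.

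Let now $\Theta : Y_U \to Y_V$ be a homeomorphism that maps fibers onto fibers, and let $\vartheta : U \to V$ be the induced bijection. By the above,
$$\Theta(x, (1, \ast)) = (\vartheta(x), (\sigma_x, \ast)) \quad \text{with} \quad \vartheta(x) = \sigma_x x.$$
Since $\Theta$ is continuous, $x \mapsto \sigma_x$ is locally constant. Its level sets form a finite clopen partition of $U$, which witnesses that $U$ and $V$ are equidecomposable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The commutator subgroup of $\Lambda$ is free of infinite rank, so it maps onto $\Sigma$. We may thus assume that $\Sigma = [\Lambda, \Lambda]$.

Every Boolean $\Sigma$-space $E$ admits a continuous equivariant injection $\iota_E : E \to \Omega$. Indeed, let $(\lambda_n)_{n \geq 1}$ represent the cosets in $\Sigma \backslash \Lambda$, let $(O_n)_{n \geq 1}$ list the compact open subsets of $E$, and put
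$$\iota_E(e)(\sigma \lambda_n) = \mathbf 1_{O_n}(\sigma^{-1} e) \quad \text{for } e \in E, \ \sigma \in \Sigma, \ n \geq 1.$$

Take $\pi : Y \to X$ as in Lemma \ref{lem-coding} and define $j : Y \to \Omega^2$ by $j(y) = (\iota_X(\pi(y)), \iota_Y(y))$. For a nonempty compact open set $U \subset X$, put
$$Z(U) = j(Y_U) \quad \text{and} \quad G(U) = G_{Z(U)}.$$
The map $j$ is a homeomorphism from the compact space $Y_U$ onto $Z(U)$. It maps the fibers of $\pi$ onto the fibers of $Z(U)$. So the saturated clopen subsets of $Z(U)$ are exactly the sets $j(Y_{U_1})$ with $U_1 \subset U$ clopen. Items $(\rm i)$ and $(\rm iii)$ now follow from items $(\rm i)$ and $(\rm ii)$ of Theorem \ref{thmD}.

It remains to prove $(\rm ii)$. We have $Z(\sigma U) = \sigma Z(U)$, so $G(\sigma U) \cong G(U)$ for all $\sigma \in \Sigma$. Together with $(\rm i)$, this shows that equidecomposable sets give isomorphic groups, and hence isomorphic factors. Conversely, assume that $\rL(G(U))$ and $\rL(G(V))$ are stably isomorphic. Theorem \ref{thmD} $(\rm iii)$ gives a homeomorphism $Y_U \to Y_V$ that maps fibers onto fibers. By Lemma \ref{lem-coding}, the sets $U$ and $V$ are equidecomposable.
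\end{proof}

\subsection*{Proofs of Theorem \ref{thmA} and Corollary \ref{corB}}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $S \neq \{0\}$. Apply Theorem \ref{thmC} to the action given by Proposition \ref{prop-measure}. For $s \neq 0$, put $G_s = G(U)$ where $\mu(U) = s$. Up to isomorphism, this group does not depend on the choice of $U$. Items $(\rm i)$ and $(\rm ii)$ follow from the corresponding items of Theorem \ref{thmC}. So does $(\rm iii)$ when $P$ and $Q$ are of type ${\rm II_1}$. If one of them is a matrix algebra, we take $s = 0 + s$ or $s = s + 0$.

Let $u \neq 0$ be an order unit and put $M = \rL(G_u)$, so that $M^{\ovt n} \cong \rL(G_{nu})$. By $(\rm i)$, the map $s \mapsto [\rL(G_s)]$ is a homomorphism from $S$ to $\mathcal T(M)$. It is injective by $(\rm ii)$ and surjective by $(\rm iii)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
$(\rm i)$ Let $S = A \sqcup \{0\}$ be obtained from $A$ by adjoining a new zero. This monoid is conical. An equality $a_1 + a_2 = b_1 + b_2$ in $A$ is refined by $c_{11} = 0_A$, $c_{12} = a_1$, $c_{21} = b_1$ and $c_{22} = a_2 - b_1$. An equality that involves the new zero is trivially refined. Apply Theorem \ref{thmA} with $u = 0_A$. Every $a \in A$ is a summand of $u$, so every $\rL(G_a)$ is a tensor factor of $\rL(G_u)$ itself.

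$(\rm ii)$ The positive cone of a totally ordered abelian group is conical and has refinement, so Theorem \ref{thmA} applies with $u = 1$. In $\Q \cap [0, +\infty)$, every nonzero element is a sum of two nonzero elements, and the equation $ns = 1$ has exactly one solution.
\end{proof}

\appendix

\section{Killing large powers with variable exponents}\label{appendix}

We prove Proposition \ref{prop-filling} using the small cancellation theory of Delzant--Gromov \cite{DG08}, in the form given by Coulon \cite{Co13a, Co13b}. We rely on the version in \cite[Section 5.1]{Co13b}, which does not require the action to be cocompact. See \cite{CO18} for a similar application.

Let a group $H$ act by isometries on a $\delta$-hyperbolic length space $X$. Let $\mathcal Q$ be an $H$-invariant family of pairs $(L, Y)$, where $Y \subset X$ is strongly quasi-convex and $L$ is a subgroup of $\Stab_H(Y)$. Let $K \lhd H$ be generated by the subgroups $L$. The {\em cone-off} $\dot X$ is obtained by attaching to $X$ a hyperbolic cone of radius $\rho$ along each $Y$. Put $\overline X = \dot X/K$.

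We use three features of this construction. First, every point of $\dot X$ lies within distance $\rho$ of $X$. Second, distinct apices are at distance at least $2\rho$. Third, the distance in $\dot X$ between two points of $X$ is the infimum of the lengths of the chains in $X$ that join them. Here a step from $y$ to $y'$ costs $d_X(y, y')$, or alternatively $\nu(d_Y(y, y'))$ if both points lie in some $Y$. The metric $d_Y \geq d_X$ is the length metric of $Y$, and $\nu$ is a concave nondecreasing function with $\nu(0) = 0$ and $\nu(t) = 2\rho$ for $t \geq \pi \sinh \rho$.

\begin{thm}[{\cite[Section 5.1]{Co13b}, \cite{Co13a}}]\label{thm-sc}
There are universal constants $\delta_0, \delta_1, \Delta_0, \rho_0 > 0$ with the following property. Assume that $\delta \leq \delta_0$ and $\rho \geq \rho_0$. Assume that for distinct pairs $(L, Y), (L', Y') \in \mathcal Q$, the $5\delta$-neighborhoods of $Y$ and $Y'$ meet in a set of diameter at most $\Delta_0$. Assume finally that every nontrivial element of every $L$ has translation length at least $10 \pi \sinh \rho$. Then:
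\begin{itemize}
\item [$(\rm a)$] $\overline X$ is a $\delta_1$-hyperbolic length space.
\item [$(\rm b)$] For $(L, Y) \in \mathcal Q$, the group $\Stab_H(Y)/L$ maps isomorphically onto the stabilizer in $H/K$ of the corresponding apex of $\overline X$.
\item [$(\rm c)$] If $x \in \dot X$ is at distance $r$ from the set of apices, then $d_{\dot X}(kx, x) \geq \min\{2r, \rho/5\}$ for every $k \in K \setminus \{1\}$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop-filling}]
Let $X$ be the Cayley graph of $\Gamma$ for a finite generating set. For $C \in \cC$, let $Y_C$ be the cylinder of a generator of $C$ (see \cite{Co13a}). It is strongly quasi-convex, it depends equivariantly on $C$, its stabilizer in $\Gamma$ is $C$, and $Y_C/C$ is bounded. The family $\cC$ is a finite union of conjugacy classes of maximal cyclic subgroups. So the $5\delta$-neighborhoods of the cylinders of distinct members of $\cC$ have uniformly bounded overlaps. Rescale $X$ so that $\delta \leq \delta_0$ and these overlaps have diameter at most $\Delta_0$.

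Fix $\rho \geq \max\{\rho_0, 1000\, \delta_1\}$. The stable translation lengths of the generators of the groups $C \in \cC$ take finitely many positive values. Choose $p_0$ so that $p_0$ times the smallest value exceeds $10 \pi \sinh \rho$. For $H$ and $p$ as in the statement, the family $\mathcal Q = \{(C^{p(C)}, Y_C) \mid C \in \cC\}$ is $H$-invariant and satisfies the assumptions of Theorem \ref{thm-sc}.

$(\rm i)$ This follows from $(\rm b)$, since $\Stab_H(Y_C) = C$.

$(\rm ii)$ The graph $X/K$ is connected and has bounded degree. The group $H/K$ acts freely on its vertices, hence properly. By $(\rm a)$, it suffices to show that the natural map $X/K \to \overline X$ is a quasi-isometry. This map is $1$-Lipschitz and its image is $\rho$-dense.

Since $p$ is bounded, the images of the cylinders in $X/K$ have diameter at most some constant $D$. By concavity, there is $c \geq 1$ with $\min\{t, D\} \leq c \, \nu(t)$ for all $t \geq 0$. So for each step of a chain, the distance in $X/K$ between its endpoints is at most $c$ times its cost. Hence $d_{X/K} \leq c \, d_{\overline X}$ on $X/K$.

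$(\rm iii)$ Let $F < H/K$ be finite. Taking a quasi-center of an orbit, we find a point $\overline x \in \overline X$ that every element of $F$ moves by at most $20 \delta_1$.

Assume first that $\overline x$ is within distance $\rho/2$ of an apex. Then $F$ moves this apex by less than $2\rho$, and so fixes it. By $(\rm b)$, the group $F$ embeds in some $C/C^{p(C)}$, which has prime order.

Otherwise, lift $\overline x$ to a point $x \in \dot X$, which is at distance at least $\rho/2$ from all apices. Each $f \in F$ has a lift $\widetilde f \in H$ with $d_{\dot X}(\widetilde f x, x) \leq 21 \delta_1$. For $f, g \in F$, the element $(\widetilde{fg})^{-1} \widetilde f \, \widetilde g$ lies in $K$ and moves $x$ by at most $63 \delta_1 < \rho/5$. It is trivial by $(\rm c)$. So $f \mapsto \widetilde f$ embeds $F$ into the torsion-free group $\Gamma$, and $F$ is trivial.
\end{proof}

\end{document}
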